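\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}

\title[Potts model with columnar disorder]{The planar Potts model with columnar disorder has an infinitely differentiable free energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $q$-state Potts model on $\bbZ^2$ with McCoy--Wu disorder: the couplings are random and constant along each column. For every integer $q\ge2$ we prove that the quenched free energy is a $C^\infty$ function of the temperature. The couplings must have smooth densities and must not be confined to a compact subset of $(0,\infty)$, but the disorder may be arbitrarily weak and its tails arbitrarily thin. Thus the transition of infinite order predicted by McCoy and Wu for the Ising model also replaces the second order transitions at $q=3,4$ and the first order transitions at $q\ge5$. We also show that the dynamical exponent is infinite at self-dual points. The proof uses no exact solution. It rests on an inequality between the end-to-end susceptibility of a layered strip and that of its dual, which shows that critical stretches can be inserted in a rare ordered region without weakening it.

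\smallskip
\noindent\emph{AMS subject classification}: 82B44, 60K37, 82B27, 60K35.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
Fix an integer $q\ge2$ and two independent IID sequences $(\mathtt h_x)_{x\in\bbZ}$ and $(\mathtt v_x)_{x\in\bbZ}$ of positive random variables. For $\beta>0$ set $H_x=\beta\mathtt h_x$ and $V_x=\beta\mathtt v_x$, and call $\bbP_\beta$ the law of these couplings. The partition function with $L$ columns and $T$ rows is
\begin{equation}
Z_{L,T}:=\sum_{\sigma}\exp\Big(-\sum_{x<L}\sum_{t\le T}H_x\ind_{\sigma_{x,t}\ne\sigma_{x+1,t}}-\sum_{x\le L}\sum_{t<T}V_x\ind_{\sigma_{x,t}\ne\sigma_{x,t+1}}\Big),
\end{equation}
where $\sigma_{x,t}\in\{1,\dots,q\}$ for $1\le x\le L$ and $1\le t\le T$. By subadditivity the free energy
\begin{equation}
F(\beta):=\lim_{L,T\to\infty}\frac1{LT}\,\bbE_\beta\log Z_{L,T}\in[0,\log q]
\end{equation}
exists. If the couplings are integrable, the convention that rewards equal spins only adds a linear function of $\beta$.

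Two quantities describe the strip of width $L$. The first is the cost of an interface. Let $Z^{ab}_{L,T}$ be the partition function with the spins of column $1$ fixed to $a$ and those of column $L$ fixed to $b$. The second is the inverse of the correlation length $\xi_L$ along the infinite strip with free sides, whose Gibbs state we denote by $\langle\cdot\rangle_L$. We set
\begin{equation}
r_L:=\lim_{T\to\infty}\frac1T\log\frac{Z^{11}_{L,T}}{Z^{12}_{L,T}},\qquad
r^*_L=\frac1{\xi_L}:=-\lim_{t\to\infty}\frac1t\log\Big(\langle\ind_{\sigma_{1,0}=\sigma_{1,t}}\rangle_L-\frac1q\Big).
\end{equation}

\subsection{The main results}
We make two assumptions.
\begin{description}
\item[(H-1)] $\bbP(\mathtt h_0<\gep)>0$ and $\bbP(\mathtt v_0>1/\gep)>0$ for every $\gep>0$.
\item[(H-2)] $\log\mathtt h_0$ and $\log\mathtt v_0$ have $C^\infty$ densities, and all derivatives of these densities are integrable.
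\end{description}

\begin{theorem}\label{th:main}
For every integer $q\ge2$, under {\bf (H-1)} and {\bf (H-2)}, $F\in C^\infty((0,\infty))$.
\end{theorem}

Log-normal couplings with any positive variances are covered. Condition (H-1) is qualitative: the probabilities in it may vanish as fast as one likes. The theorem follows from an estimate on strips.

\begin{theorem}\label{th:strip}
Under the same assumptions, for every $K>0$ and every compact $I\subset(0,\infty)$, and for all sufficiently large $L$,
\begin{equation}\label{eq:strip}
\sup_{\beta\in I}\bbP_\beta\big(\min(r_L,r_L^*)>L^{-K}\big)\le L^{-K}.
\end{equation}
\end{theorem}

At a critical point with dynamical exponent $z$, both $r_L$ and $r_L^*$ would be of order $L^{-z}$. So \eqref{eq:strip} excludes every finite $z$. At a self-dual point this takes a simple form.

\begin{corollary}\label{th:selfdual}
Assume in addition that $\beta$ is such that $e^{H_0}-1$ and $q/(e^{V_0}-1)$ have the same law. Then $\log\xi_L/\log L\to\infty$ almost surely.
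\end{corollary}

We do not prove that $F$ fails to be analytic at the critical point, nor the predicted scaling $\log\xi_L\asymp\sqrt L$. Couplings bounded away from $0$ and $\infty$, and noninteger $q$, are not covered.

\subsection{Origin of the problem and earlier work}
McCoy and Wu \cite{MW} introduced the case $q=2$; see also \cite{ShM}. They expressed its free energy as an integral of Lyapunov exponents of random $2\times2$ matrices, and predicted that the transition survives but the free energy becomes $C^\infty$. Comets, Giacomin and Greenblatt \cite{CGG} proved this, together with nonanalyticity, for the continuum approximation used in \cite{MW}. The critical Lyapunov exponent of the lattice matrices was analyzed in \cite{GG}, in the paper of Collin, Giacomin, Greenblatt and Hu \cite{CGGH} that motivated the present work, and in \cite{Co,DSS}.

Much of the interest of these matrices comes from the belief that the behavior they describe is universal. Fisher \cite{Fi} attributed it to an infinite disorder fixed point of a renormalization group. Senthil and Majumdar \cite{SeM} argued that the same fixed point governs the strongly disordered Potts model for every $q$, and conjectured that it also describes the first order case at arbitrarily weak disorder. Numerical support is in \cite{CCB}. Without disorder the behavior does depend on $q$: the transition is continuous for $q\le4$ \cite{DST} and has a latent heat for $q>4$ \cite{DGHMT}.

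For $q\ge3$ no reduction to small matrices is known, and the renormalization group is only controlled at strong disorder. At weak disorder one has to exclude a fixed point at intermediate disorder, which would give a transition of finite order. The closest rigorous results that we know are the rounding theorem of Aizenman and Wehr \cite{AW} and its quantum version \cite{GAL}. They concern the first derivative of the free energy.

Our argument runs as follows. A rare block of columns can act like a single column with a large vertical coupling $\Gamma$. Let $e^{-\theta\Gamma}$ be the best probability with which this happens. Suppose that typical strips of width $L$ have $r_L$ and $r^*_L$ polynomial in $L$. We show that typical strips can then be inserted between rare blocks with $\Gamma$ of order $\log L$ without weakening their joint effect, in the model or in its dual. Each strip can be given about $L$ different widths. This entropy lowers $\theta$ by a fixed amount, so $\theta=0$. But then rare blocks make $r_L$ or $r_L^*$ smaller than any power of $L$, a contradiction.

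That the inserted strips do no harm is the content of Theorem~\ref{th:ineq}. It plays the role of the statement of Kane and Fisher \cite{KF} that repulsive interactions do not heal a weak link. Its proof uses the duplicated variables of Ginibre \cite{Gi}, a four point inequality of the type found by Lebowitz \cite{Le}, and a telescoping sum along a line, as in Lebowitz and Pfister \cite{LP}. The auxiliary coins of Section~\ref{sec:bricks} are adapted from Liggett, Schonmann and Stacey \cite{LSS}. Trading a change of temperature for a change of the disorder law is a classical device, see \cite{CCFS,GT}.

\subsection{Plan of the paper}
Section~\ref{sec:tools} collects the tools. In Section~\ref{sec:proof} we state Theorem~\ref{th:ineq} and Propositions~\ref{th:bricks} and~\ref{th:cost}, and deduce the main results from them. These three statements are proved in Sections~\ref{sec:ineq}, \ref{sec:bricks} and~\ref{sec:cost}.

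\section{Tools from the random cluster representation}\label{sec:tools}

\subsection{The measure}
To an edge with coupling $J$ we associate $p=1-e^{-J}$. Then $Z=\sum_\omega q^{k(\omega)}\prod_ep_e^{\omega_e}(1-p_e)^{1-\omega_e}$, where $k(\omega)$ is the number of clusters, and the summands define the FK measure. We use the following facts freely \cite{Gr}.
\begin{enumerate}
\item FK measures satisfy the FKG inequality and the domain Markov property. They increase with the couplings and with the wiring of the boundary.
\item Given all the other edges, an edge is open with probability in $[p/q,p]$ and closed with probability in $[e^{-J},qe^{-J}]$.
\item Two parallel edges are equivalent to one edge that carries the sum of their couplings.
\item In the plane, the dual configuration is an FK configuration with couplings $J^*$ given by $(e^J-1)(e^{J^*}-1)=q$.
\end{enumerate}
The dual model has horizontal couplings $V_x^*$ and vertical couplings $H_x^*$. It satisfies (H-1) too. By (H-2), in both models the law of finitely many couplings is continuous in $\beta$ for the total variation distance.

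\subsection{Words}
We call \emph{link} the set of horizontal edges between two consecutive columns. A \emph{word} is a finite alternating sequence of links and columns, each labelled by its coupling.

A \emph{column word} $u=V_1H_1\cdots H_{n-1}V_n$ defines an infinite strip, whose free FK measure is denoted by $\phi_u$. A \emph{link word} $w=H_0uH_n$ has in addition two \emph{walls}, the vertex sets $\{0\}\times\bbZ$ and $\{n+1\}\times\bbZ$. We say that $w$ has $n$ columns, and we write $\phi_w^1$ for its FK measure with wired walls. With $\lr^*$ for dual connection, set
\begin{equation}
\chi(u):=\sum_{t\in\bbZ}\phi_u\big((1,0)\lr(n,t)\big),\qquad
\chi^*(w):=\sum_{t\in\bbZ}\phi^1_w\big((\tfrac12,\tfrac12)\lr^*(n+\tfrac12,t+\tfrac12)\big).
\end{equation}

Let $Z_T^{ab}$ be the Potts partition function of $w$ on $T$ rows, with the walls colored $a$ and $b$. Its transfer matrix is $\mathsf T_{ab}=\mathsf V^{1/2}\mathsf D_{ab}\mathsf V^{1/2}$. Here $\mathsf V$ is the positive definite matrix of the vertical weights and $\mathsf D_{ab}$ is the diagonal matrix of the horizontal weights. Let $\lambda_{ab}$ be its top eigenvalue and set
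\[
r(w):=\log(\lambda_{11}/\lambda_{12}).
\]
The ratio $Z_T^{12}/Z_T^{11}$ is the probability, with the two walls wired together, that no open path crosses from wall to wall. Hence $r(w)>0$, and $r$ increases when a coupling is increased or when $w$ is replaced by a subword.

Similarly, let $r^*(u)$ be the exponential decay rate in $T$ of the probability that the free box of $u$ with $T$ rows is crossed from top to bottom. Changing the top and bottom rows, or their wiring, costs a factor that does not depend on $T$. So $r^*(u)$ is also the decay rate of $\phi_u((x,0)\lr(x,t))$, for every column $x$. The dual of $u$ is a link word $u^*$ with $n-1$ columns, and
\begin{equation}\label{eq:dual}
r^*(u)=r(u^*),\qquad \chi(u)=\chi^*(u^*).
\end{equation}
We write $u_n$ and $w_n=H_0u_nH_n$ for the random words with $n$ columns. Then $r_L^*=r^*(u_L)$, and $r_L$ is distributed like $r(w_{L-2})$.

\subsection{Relaxation along a strip}
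Let $\rho_T(w)$ be the probability that $T$ rows of $w$ contain no crossing from wall to wall, when each wall is wired separately and the top and bottom are free.

\begin{lemma}\label{th:mix}
Let $w$ be a link word with $n$ columns.
\begin{enumerate}
\item $\rho_T(w)\le q^{n+1}e^{-r(w)(T-1)}$.
\item Let $D$ be a decreasing event that depends on the rows $[a,b]$. Let $\psi$ be an FK measure of $w$ on an interval of rows containing $[a-T,b+T]$, with each wall wired. Let $\bar\psi$ be the measure on $[a-T,b+T]$ with the whole boundary wired. Then $\bar\psi(D)\le\psi(D)\le\bar\psi(D)+2\rho_T(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\rho_T\le qZ_T^{12}/Z_T^{11}$ and $Z_T^{12}\le q^n\lambda_{12}^{T-1}$. The sequence $Z^{11}_T\ge1$ is submultiplicative, so $Z_T^{11}\ge\lambda_{11}^T\ge\lambda_{11}^{T-1}$. This gives (1).

The lower bound in (2) is monotonicity. Except with probability $2\rho_T$, both $[a-T,a-1]$ and $[b+1,b+T]$ contain a crossing. Given the two outermost crossings, the region between them is wired, and its measure dominates $\bar\psi$.
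\end{proof}

From now on $K$ is a positive integer. If $n\le L$ and $r(w)\ge L^{-K}$, then (1) gives, for $L$ large depending only on $q$ and $K$,
\begin{equation}\label{eq:rho}
\sum_{t\ge L^{K+2}}\rho_t(w)\le e^{-L}.
\end{equation}

\begin{lemma}\label{th:rstar}
Let $w=H_0uH_n$ satisfy $n\le L$, $r(w)\ge L^{-K}$ and $\chi^*(w)>1$. If $L$ is large, depending only on $q$ and $K$, then $r^*(u)\ge L^{-2K-5}$.
\end{lemma}

\begin{proof}
Set $T=L^{K+2}$, and let $D$ be the event that no open path in $u$ joins row $-T$ to row $T$. For $|t|\ge T$ the term of index $t$ in $\chi^*(w)$ is at most $\rho_{|t|}$. For $|t|<T$ the dual connection implies $D$ unless one of the blocks $[1,T]$ and $[1-T,0]$ has no crossing. So
\[
1<2T\phi^1_w(D)+(4T+2)e^{-L}.
\]
By Lemma~\ref{th:mix}(2), $D$ has probability at least $1/(4T)$ in the fully wired box of rows $[-2T,2T]$. The same bound therefore holds under $\phi_u$, given the edges outside these rows. Stacking such boxes we obtain $r^*(u)\ge1/(4T(4T+1))$.
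\end{proof}

\subsection{Comparison of words}
For link words $w$ and $w'$, we write $w\succeq w'$ if the following holds for all column words $u$ and $u'$: the partition of the vertices of $u$ and $u'$ into clusters is stochastically coarser under $\phi_{uwu'}$ than under $\phi_{uw'u'}$. This relation is transitive, and it holds when $w$ is obtained from $w'$ by increasing couplings. Moreover $w_1\succeq w_1'$ and $w_2\succeq w_2'$ imply $w_1uw_2\succeq w_1'uw_2'$.

We denote by $(J,\Gamma,J)$ the link word made of one column with coupling $\Gamma$ between two links with coupling $J$. If $u$ contains a subword $w\succeq(J,\Gamma,J)$, two vertices at distance $t$ in a column next to $w$ are connected with probability at least $c(1-qe^{-\Gamma})^t$. Hence
\begin{equation}\label{eq:slow}
r^*(u)\le2qe^{-\Gamma}\qquad\text{provided that } 2qe^{-\Gamma}\le1 .
\end{equation}

\section{The proof of the main results}\label{sec:proof}

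\subsection{An inequality for the two susceptibilities}

\begin{theorem}\label{th:ineq}
For every integer $q\ge2$ and every link word $w=H_0uH_n$,
\begin{equation}\label{eq:ineq}
\chi(u)\,\chi^*(w)\le\frac q2\coth\frac{H_0}2\coth\frac{H_n}2 .
\end{equation}
\end{theorem}

The bound depends neither on the width nor on the inner couplings. The restriction $q\ge2$ is natural. For the homogeneous critical model, conformal invariance predicts that the left side is of order $n^{2-4x_s}$, where the boundary spin exponent satisfies $x_s\ge1/2$ exactly when $q\ge2$.

\subsection{Building a strong column out of bricks}
Fix an integer $T$ and divide the rows into \emph{slabs} $S_i=[iT,(i+1)T)$. Let $b$ be a column word with at least two columns. Its \emph{box} $B_i$ is the subgraph induced by $S_i\cup S_{i+1}$, and $\hat B_i$ is the subgraph induced by $S_{i-1}\cup\dots\cup S_{i+2}$. The first and last columns of $b$ meet $S_i$ and $S_{i+1}$ in four segments. The box is \emph{good} if one cluster of the configuration restricted to $B_i$ contains more than half of each of these segments. Otherwise it is \emph{bad}. We say that $b$ is a \emph{$(T,\gep)$-brick} if $B_0$ is bad with probability at most $\gep$ under the free measure of $\hat B_0$.

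Given $b_1,\dots,b_M$ and $J_0>0$, we define a link word $[b_1,\dots,b_M]_{J_0}$ in three steps. We identify the last column of $b_a$ with the first column of $b_{a+1}$, adding their couplings. We add $J_0$ to the couplings of the two extreme columns. Finally we attach a link with coupling $J_0$ at each end.

\begin{proposition}\label{th:bricks}
There are an absolute constant $C_0$ and a number $J=J(q,T,J_0)>0$ with the following property. If $M\ge1$, $0<C_0\gep<1$ and $b_1,\dots,b_M$ are $(T,\gep)$-bricks, then
\[
[b_1,\dots,b_M]_{J_0}\succeq\Big(J,\ M\log\frac1{C_0\gep},\ J\Big).
\]
\end{proposition}

It is essential that $J$ does not depend on $M$.

\subsection{The cost of a strong column}
We say that $\theta>0$ is \emph{attainable at $\beta$} if there are $J>0$, $C<\infty$ and a neighborhood $U$ of $\beta$ with the following property. For every large $\Gamma$ there is a Borel set $\mathcal F_\Gamma$ of link words, all with the same number $n_\Gamma\le C\Gamma$ of columns, such that
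\begin{equation}
w\succeq(J,\Gamma,J)\ \text{ for } w\in\mathcal F_\Gamma,\qquad \bbP_{\beta'}(\mathcal F_\Gamma)\ge e^{-\theta\Gamma}\ \text{ for }\beta'\in U .
\end{equation}

\begin{proposition}\label{th:cost}
Fix $\beta$ and $K$. Suppose that, for infinitely many $L$, at least $L/5$ integers $n\in[L/3,L]$ satisfy
\begin{equation}\label{eq:hyp}
\bbP_\beta\big(r(w_n)\ge L^{-K},\ \chi^*(w_n)\le\log L\big)\ge\tfrac14 .
\end{equation}
Then every $\theta>0$ is attainable at $\beta$. The same statement holds for the dual model.
\end{proposition}

\subsection{The estimate on strips}

\begin{proof}[Proof of Theorem~\ref{th:strip}]
We may take $K$ integer. Suppose that there are $L_k\to\infty$ and $\beta_k\to\beta\in I$ such that
\begin{equation}\label{eq:contra}
\bbP_{\beta_k}\big(\min(r_{L_k},r^*_{L_k})>L_k^{-K}\big)>L_k^{-K}.
\end{equation}
Let $L=\lfloor L_k^{1/2}\rfloor$. The strip of width $L_k$ contains $L$ independent strips of width $L$, and $r$ and $r^*$ increase when we pass to a substrip. Therefore
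\[
\bbP_{\beta_k}\big(\min(r_L,r_L^*)\ge L^{-3K}\big)\ge L^{-3K/L}\longrightarrow1 .
\]
Along a subsequence, $\beta_k-\beta$ has constant sign. If $\beta_k\le\beta$, monotonicity gives $\bbP_\beta(r_L\ge L^{-3K})\to1$. If $\beta_k\ge\beta$, it gives the same for $r^*_L$, which by \eqref{eq:dual} is the corresponding statement for the dual model. The rest of the argument is symmetric under duality, so we treat the first case.

For each $n\in[L/2,L-2]$, one of the events $\{\chi^*(w_n)\le1\}$ and $\{\chi^*(w_n)>1\}$ has $\bbP_\beta$-probability at least $1/2$. If it is the first one, \eqref{eq:hyp} holds for large $L$, with $3K$ in place of $K$. If it is the second one, Lemma~\ref{th:rstar} and Theorem~\ref{th:ineq} show that for large $L$
\[
\bbP_\beta\big(r^*(u_n)\ge L^{-6K-5},\ \chi(u_n)\le\log L\big)\ge\tfrac14 ,
\]
because the law of the right side of \eqref{eq:ineq} does not depend on $n$. By \eqref{eq:dual} this is \eqref{eq:hyp} for the dual model, with $n-1$ columns. One of the two alternatives holds for at least $L/5$ values of $n$, for infinitely many $L$. By Proposition~\ref{th:cost}, $\theta=1/(2K)$ is attainable at $\beta$ in the model or in its dual.

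Suppose that it is attainable in the model. For $N$ large choose $\Gamma$ with $2qe^{-\Gamma}=N^{-K}$. The word $u_N$ contains $cN/\log N$ disjoint link words with $n_\Gamma$ columns, and each belongs to $\mathcal F_\Gamma$ with probability at least $cN^{-1/2}$. By \eqref{eq:slow},
\[
\sup_{\beta'\in U}\bbP_{\beta'}(r_N^*>N^{-K})\le\exp(-N^{1/3}).
\]
If $\theta$ is attainable in the dual model, we get this bound for $r_N$. In both cases \eqref{eq:contra} is contradicted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{th:selfdual}]
By \eqref{eq:dual}, $r_L^*$ has the law of $r_{L+1}$, and $r_{L+1}\le r_L$. So \eqref{eq:strip} gives $\bbP_\beta(r_L^*\le L^{-K})\ge1/3$ for large $L$. By independence, $\bbP_\beta(r^*_{L^2}>L^{-K})\le(2/3)^L$. We conclude by the Borel--Cantelli lemma, since $\xi_L$ increases with $L$ and $K$ is arbitrary.
\end{proof}

\subsection{From strips to the free energy}
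Let $Z_T[x,y]$ be the free partition function of the columns $x,\dots,y$ on $T$ rows. Set $f[x,y]=\lim_TT^{-1}\log Z_T[x,y]$, with $f[x,y]=0$ if $x>y$, and
\[
\delta[x,y]:=f[x,y]-f[x+1,y]-f[x,y-1]+f[x+1,y-1].
\]
Then $f[1,L]=\sum_{1\le x\le y\le L}\delta[x,y]$. Adding a column changes the number of clusters by at most $T$, so $|\delta|\le2\log q$.

\begin{lemma}\label{th:delta}
For $L\ge3$ we have $0\le\delta[0,L+1]\le\min(r_L,r_L^*)$.
\end{lemma}

\begin{proof}
Let $\Phi$ and $\phi$ be the free FK measures on $T$ rows of the columns $[0,L+1]$ and $[1,L]$. Let $\mathcal L$ and $\mathcal R$ be the events that the first link, respectively the last link, is entirely closed. Then
\[
Q:=\frac{Z_T[0,L+1]\,Z_T[1,L]}{Z_T[0,L]\,Z_T[1,L+1]}=\frac{\Phi(\mathcal L\cap\mathcal R)}{\Phi(\mathcal L)\Phi(\mathcal R)},
\]
and $Q\ge1$ by FKG.

Let $E$ be the event that the columns $[1,L]$ are crossed from top to bottom. On $E$, condition on the leftmost such crossing and on all edges to its left. This determines $\mathcal L$, and the conditional measure on the right dominates $\Phi$. Hence $\Phi(\mathcal L\cap\mathcal R\cap E)\le\Phi(\mathcal L)\Phi(\mathcal R)$. Since $\Phi(E\mid\mathcal L\cap\mathcal R)=\phi(E)$, we get $Q\le1/\phi(E)$, so $\delta\le r_L^*$.

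Summing over the edges of column $0$ and of the first link gives $Z_T[0,L]=Z_T[1,L]\,\phi(A)$. Here $A$ is an increasing function of the partition of column $1$ into clusters. Likewise $Z_T[1,L+1]=Z_T[1,L]\,\phi(A')$, where $A'$ is an increasing function of the partition of column $L$. Let $N$ be the event that columns $1$ and $L$ are not connected. On $N$ the two sums factorize, so
\[
Z_T[0,L+1]\,\Phi(N)=Z_T[1,L]\,\phi(AA'\ind_N).
\]
Condition on the clusters of column $1$. They determine $A$ and $N$, and outside them the measure is free and hence dominated by $\phi$. So $\phi(AA'\ind_N)\le\phi(A)\phi(A')$. Thus $Q\le1/\Phi(N)\le Z^{11}_{L,T}/Z^{12}_{L,T}$, and $\delta\le r_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $s=\log\beta$ and $D_\ell(s)=\bbE_\beta\,\delta[1,\ell]$. Let $\|\cdot\|$ be the supremum norm on a fixed compact interval of values of $s$. By Lemma~\ref{th:delta} and Theorem~\ref{th:strip}, $\|D_\ell\|=O(\ell^{-K})$ for every $K$. In particular
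\begin{equation}\label{eq:series}
F(e^s)=\sum_{\ell\ge1}D_\ell(s).
\end{equation}
Now $D_\ell(s)$ is the integral of a function bounded by $2\log q$, which does not depend on $s$, against a product of $2\ell-1$ densities, each translated by $s$. By (H-2) and the Leibniz rule, $D_\ell$ is smooth and $\|D_\ell^{(k)}\|\le C_k\ell^k$. The Landau--Kolmogorov inequality on an interval,
\[
\|D_\ell^{(k)}\|\le C'_k\big(\|D_\ell\|+\|D_\ell\|^{1/2}\|D_\ell^{(2k)}\|^{1/2}\big),
\]
shows that $\sum_\ell\|D_\ell^{(k)}\|<\infty$ for every $k$. So \eqref{eq:series} can be differentiated term by term any number of times.
\end{proof}

\section{The inequality for the two susceptibilities}\label{sec:ineq}

In this section we prove Theorem~\ref{th:ineq}. We replace the walls by columns of Ising spins with a variable vertical coupling. At coupling zero these columns measure $\chi(u)$, and at large coupling they measure $1/\chi^*(w)$. A differential inequality joins the two regimes.

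\subsection{Step 1: two correlation inequalities}
Consider a ferromagnetic Potts model on a finite graph, in which some of the spins are restricted to the colors $\{1,2\}$. Set $s_x=\ind_{\sigma_x=1}-\ind_{\sigma_x=2}$ and $\nu_x=s_x^2$. We allow an additional weight $\exp(\sum_xb_x\nu_x)$ with $b_x\ge0$.

\begin{lemma}\label{th:ginibre}
For all vertices $x,y,z,z'$, the correlation $\langle s_xs_y\rangle$ is nondecreasing in the fields $b$, and
\begin{equation}\label{eq:four}
\langle s_xs_ys_zs_{z'}\rangle-\langle s_xs_y\rangle\langle s_zs_{z'}\rangle\ge\langle s_xs_z\rangle\langle s_{z'}s_y\rangle-\langle s_xs_{z'}\rangle\langle s_zs_y\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Generate the uniform spin $\sigma_x$ from three independent variables: $\nu_x\in\{0,1\}$, a uniform sign $\eta_x$, and a uniform $\tau_x\in\bbZ/(q-2)\bbZ$. We put $s_x=\nu_x\eta_x$, and $\tau_x$ gives the color when $\nu_x=0$. At restricted vertices $\nu_x=1$, and for $q=2$ we omit $\tau$. With $d_{xy}=\ind_{\tau_x=\tau_y}$,
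\begin{equation}\label{eq:split}
\ind_{\sigma_x=\sigma_y}=\nu_x\nu_y\frac{1+\eta_x\eta_y}2+(1-\nu_x)(1-\nu_y)d_{xy}.
\end{equation}
Take an independent copy of the system, marked by tildes. Let $\mathcal C$ be the set of polynomials with nonnegative coefficients in the following generators:
\begin{enumerate}
\item the nonnegative symmetric functions of $(\nu_x,\tilde\nu_x)$, and $\nu_x-\tilde\nu_x$;
\item $\eta_x\pm\tilde\eta_x$;
\item $\tilde d_{xy}\pm d_{xy}$.
\end{enumerate}
Each element of $\mathcal C$ has nonnegative mean under the a priori product measure. Indeed, the mean of a monomial factorizes over the three types. For types (1) and (2) it factorizes over the vertices, and each factor either vanishes by symmetry or has a nonnegative integrand. For type (3) we use Ginibre's theorem \cite{Gi}: if the $f_i$ are real positive definite functions on a product of finite cyclic groups, then $\iint\prod_i(f_i(\tilde\tau)\pm f_i(\tau))\,\mathrm d\tau\,\mathrm d\tilde\tau\ge0$ for every choice of signs.

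Call $A$ \emph{positive} if $A\pm\tilde A\in\mathcal C$, and \emph{negative} if $\tilde A\pm A\in\mathcal C$. Each class is closed under sums and products, because
\[
2(AB\pm\tilde A\tilde B)=(A+\tilde A)(B\pm\tilde B)+(A-\tilde A)(B\mp\tilde B).
\]
The variables $\nu_x$, $\eta_x$ and $s_x$ are positive, while $1-\nu_x$ and $d_{xy}$ are negative. By \eqref{eq:split}, the Boltzmann weight of the doubled system is a constant times the exponential of an element of $\mathcal C$. So elements of $\mathcal C$ have nonnegative mean in the doubled Gibbs state.

For the first claim apply this to $(s_xs_y-\tilde s_x\tilde s_y)(\nu_z-\tilde\nu_z)$. For \eqref{eq:four} apply it to $(s_x+\tilde s_x)(s_{z'}+\tilde s_{z'})(s_z-\tilde s_z)(s_y-\tilde s_y)$, noting that odd correlations of $s$ vanish.
\end{proof}

\subsection{Step 2: a differential inequality}
Put spins restricted to $\{1,2\}$ on the two walls of $w$, with vertical couplings $\Gamma$ on the left and $\Gamma'$ on the right. In the infinite strip define
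\[
g(t)=\langle s_{0,0}s_{0,t}\rangle,\qquad \varphi(t)=\langle s_{0,t}s_{n+1,0}\rangle,\qquad X(\Gamma,\Gamma')=\sum_{t\in\bbZ}\varphi(t).
\]
The transfer matrix has positive entries. So correlations decay exponentially, locally uniformly in $\Gamma,\Gamma'\ge0$, and
\[
\partial_\Gamma X=\frac12\sum_{t,j}\operatorname{Cov}\big(s_{0,t}s_{n+1,0}\,,\,s_{0,j}s_{0,j+1}\big).
\]
If $t=j-k$ with $k\ge0$, then by \eqref{eq:four} the covariance is at least $g(k)\varphi(j+1)-g(k+1)\varphi(j)$. Summing over $j$ gives $(g(k)-g(k+1))X$. Summing over $k$ then gives $X$, because $g(0)=1$ and $g(\infty)=0$. The terms with $t\ge j+1$ also contribute at least $X$, as one sees by exchanging the roles of $j$ and $j+1$. Thus $\partial_\Gamma X\ge X$, and in the same way $\partial_{\Gamma'}X\ge X$. Therefore
\begin{equation}\label{eq:ode}
X(\Gamma,\Gamma)\ge e^{2\Gamma}X(0,0).
\end{equation}

At $\Gamma=\Gamma'=0$ the wall spins can be summed out. This produces a field $b\ge0$ on columns $1$ and $n$. It also replaces $s_{0,t}$ by $\tanh(H_0/2)s_{1,t}$, and similarly on the right. At $b=0$ we have $\langle s_xs_y\rangle=(2/q)\phi_u(x\lr y)$. So Lemma~\ref{th:ginibre} yields
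\begin{equation}\label{eq:zero}
X(0,0)\ge\frac2q\tanh\frac{H_0}2\tanh\frac{H_n}2\;\chi(u).
\end{equation}

\subsection{Step 3: large coupling}
Set $h=e^{-\Gamma}$. The transfer matrix for $\Gamma=\Gamma'$ is similar to $(1+h\mathsf X)(1+h\mathsf X')\mathsf T$. Here $\mathsf T=\bigoplus_{a,b\in\{1,2\}}\mathsf T_{ab}$, and $\mathsf X$ and $\mathsf X'$ change the color of the left and of the right wall. This matrix commutes with the global exchange of the colors $1$ and $2$.

Let $\lambda=\lambda_{11}=\lambda_{22}$, and let $\omega_1$ and $\omega_2$ be the normalized positive eigenvectors of $\mathsf T_{11}$ and $\mathsf T_{22}$. Since $\lambda_{12}=\lambda_{21}<\lambda$, at $h=0$ the eigenvalue $\lambda$ is simple in the even sector and in the odd sector. Call $\lambda_\pm(h)$ its two continuations. For small $h$ they are the two largest eigenvalues. The first order corrections vanish, and second order perturbation theory gives
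\begin{equation}\label{eq:pert}
\lambda_+-\lambda_-=2\lambda h^2\Big\langle\omega_1,\Big(1+\sum_{t\ge1}\lambda^{-t}\big(\mathsf T_{12}^t+\mathsf T_{21}^t\big)\Big)\omega_2\Big\rangle+O(h^3).
\end{equation}
The term $1$ comes from $h^2\mathsf X\mathsf X'\mathsf T$, and the series comes from $\mathsf T(\lambda-\mathsf T)^{-1}$ acting on the blocks $12$ and $21$.

The terms of the scalar product are indexed by $t\in\bbZ$, and each is the infinite height limit of a ratio of partition functions. In the denominator both walls have color $1$. In the numerator the left wall changes to color $2$ above row $0$, and the right wall changes above row $t$. This ratio is the $\phi^1_w$-probability that no open path joins the lower halves of the walls to the upper halves. That event is $(\frac12,\frac12)\lr^*(n+\frac12,t+\frac12)$. So the scalar product in \eqref{eq:pert} equals $\chi^*(w)$.

The rows form a reversible Markov chain with nonnegative spectrum, and the wall spins have mean $0$ and variance $1$. Hence $\varphi(t)\le(\lambda_-/\lambda_+)^{|t|}$, and as $\Gamma\to\infty$
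\[
X(\Gamma,\Gamma)\le\frac2{1-\lambda_-/\lambda_+}=\frac{(1+o(1))\,e^{2\Gamma}}{\chi^*(w)} .
\]
With \eqref{eq:ode} and \eqref{eq:zero} this proves Theorem~\ref{th:ineq}. \qed

\section{From bricks to a strong column}\label{sec:bricks}

In this section we prove Proposition~\ref{th:bricks}, with $C_1=32000^4$ and $C_0=2C_1$. We represent sums of couplings by parallel edges, so that distinct bricks have no edge in common. The edges with coupling $J_0$ are called \emph{extra}. Let $\phi$ be the free FK measure of the infinite strip without the extra edges.

\subsection{Step 1: geometry}
For a \emph{site} $(a,i)\in\{1,\dots,M\}\times\bbZ$, let $B_{a,i}\subset\hat B_{a,i}$ be the boxes of $b_a$. The site is good or bad according to $B_{a,i}$. Nearest neighbor boxes share a segment. So if both are good, their large clusters intersect.

Two sites are \emph{adjacent} if $|a-a'|\le1$ and $|i-i'|\le2$. \emph{Components} are the connected components of the set of bad sites for this adjacency. Let $A$ be a finite connected set of sites. Its \emph{span} is the smallest interval containing all its indices $i$, and we write $i_A$ for the lowest of them. The span has fewer than $2|A|$ elements. We call $A$ \emph{touching} if it contains a site with $a\in\{1,M\}$, and \emph{crossing} if it contains a site for every $a$.

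For each $a$ we can select at least a quarter of the sites of $A$ with first coordinate $a$, rounded up, with indices at least $4$ apart. The boxes $\hat B$ of the selected sites have no edge in common. Hence, whatever the configuration outside $\hat B_A:=\bigcup_{(a,i)\in A}\hat B_{a,i}$,
\begin{equation}\label{eq:peierls}
\phi(A\text{ is all bad}\mid\cdot)\le\gep^{e(A)},\qquad\phi(A\text{ is all good}\mid\cdot)\ge2^{-|A|}.
\end{equation}
Here $e(A)=\max(M,|A|/4)$ if $A$ is crossing, and $e(A)=|A|/4$ otherwise. The second bound follows from FKG.

The adjacency graph has degree at most $14$, so a site lies in at most $40^k$ connected sets of size $k$. In particular all components are a.s.\ finite. At most $2(4k+1)40^k\le400^k$ touching connected sets of size $k$ have a given $i$ in their span. Since $32000^k\gep^{\max(j,k/4)}\le(C_1\gep)^j$ for every $j\ge0$, the sums over these sets satisfy
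\begin{equation}\label{eq:sums}
\sum_{A\text{ touching}}8^{|A|}\gep^{e(A)}\le\frac19,\qquad\sum_{A\text{ crossing}}8^{|A|}\gep^{e(A)}\le\frac\kappa9,\qquad\text{where }\kappa:=(C_1\gep)^M .
\end{equation}

Call $i$ \emph{clear} if it is not in the span of a touching component. We claim the following.

\smallskip
\noindent$(\ast)$ \emph{If $i\le k$ are clear and no crossing component has $i\le i_A<k$, then $(1,i)$, $(M,i)$, $(1,k)$ and $(M,k)$ are joined by nearest neighbor paths of good sites.}
\smallskip

The four sites are good. Minimal separating sets in a strip of $\bbZ^2$ are $*$-connected (see \cite{Ti}), so it suffices to check that no single component $A$ separates two of them. If $A$ is not touching, it avoids $\{a=1\}$, $\{a=M\}$ and some row. If it is touching but not crossing, it avoids the rows $i$ and $k$ and all the sites with some value of $a$. If it is crossing, its span is disjoint from $[i,k]$. This proves $(\ast)$.

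\subsection{Step 2: domination by independent variables}
Take independent Bernoulli coins $y_i$ of mean $1/2$ and $z_i$ of mean $\kappa$, and call $P$ the joint law of the coins and the configuration. Set $Y_i=y_i\ind_{\{i\text{ clear}\}}$. Set $W_i=1$ if $z_i=1$ or if some crossing component has $i_A=i$, and $W_i=0$ otherwise.

Let $\mathcal O$ be an event of positive probability that prescribes the values of finitely many $Y_j$ and $W_j$. We claim that for every touching connected set $A$
\begin{equation}\label{eq:cond}
P(A\text{ is a component}\mid\mathcal O)\le c_A\,8^{|A|}\gep^{e(A)} .
\end{equation}
Here $c_A=1/\kappa$ if $A$ is crossing and $\mathcal O$ involves $W_{i_A}$, and $c_A=1$ otherwise.

To prove this, fix the configuration outside $\hat B_A$. It determines the state of all the sites that are neither in $A$ nor adjacent to $A$. Let $\Sigma$ be the set of bad sites among them. Let $\mathcal N$ be the increasing event that all sites adjacent to $A$, and not in $A$, are good. Then $A$ is a component exactly when $\mathcal N$ holds and $A$ is all bad, and in this case the set of bad sites is $\Sigma\cup A$. If $\mathcal N$ holds and $A$ is all good, the set of bad sites is $\Sigma$. By FKG, applied to each of these two events, and by \eqref{eq:peierls}, the first is at most $2^{|A|}\gep^{e(A)}$ times as likely as the second.

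The only effect of the additional component $A$ is to force $Y_j=0$ on its span and, if it is crossing, $W_{i_A}=1$. Without $A$, the coins produce each of these values with probability at least $1/2$ and $\kappa$ respectively. So the conditional probability of $\mathcal O$ given the bad set $\Sigma\cup A$ is at most $c_A4^{|A|}$ times that given $\Sigma$. Integrating over the configuration outside $\hat B_A$ gives \eqref{eq:cond}.

Now combine \eqref{eq:cond} and \eqref{eq:sums}. If $\mathcal O$ does not involve $W_i$, then $P(W_i=1\mid\mathcal O)\le\kappa+\kappa/9$. If $\mathcal O$ does not involve $Y_i$, then $P(Y_i=1\mid\mathcal O)\ge\frac12(1-\frac29)$. Revealing the variables one at a time, we obtain on any finite range of indices a coupling with independent Bernoulli variables $Y_i'\le Y_i$ of mean $1/3$ and $W_i'\ge W_i$ of mean $2\kappa$.

\subsection{Step 3: the partition of the walls}
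For $\mu\in(0,1)$ we define a random partition $\Pi_\mu$ of the wall vertices. Each slab is \emph{marked} with probability $\mu$, and each boundary between two slabs is \emph{cut} with probability $2\kappa$, all independently. Two wall vertices are in the same class if their slabs are marked and no cut lies between them. All other vertices are singletons.

The free measure of $w:=[b_1,\dots,b_M]_{J_0}$, with no wiring on the walls, dominates the product of $\phi$ and of Bernoulli percolation with parameter $p_0=(1-e^{-J_0})/q$ on the extra edges. Mark slab $i$ if $Y_i'=1$ and all its extra edges are open. Put a cut above it if $W'_i=1$. By $(\ast)$, the partition that $w$ induces on the walls is stochastically coarser than $\Pi_\mu$, with $\mu=p_0^{4T}/3$.

Let $w'=(J,\Gamma,J)$, with $J=\mu/(2T)$ and $e^{-\Gamma}=(C_0\gep)^M\ge2\kappa$. Under any wiring, the FK measure of $w'$ is dominated by Bernoulli percolation with parameters $p_e$. In this percolation, open all vertical edges inside the slabs, and mark a slab if one of its $2T$ horizontal edges is open. We see that the partition induced by $w'$ is stochastically finer than $\Pi_\mu$.

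\subsection{Step 4: conclusion}
Fix column words $u$ and $u'$. Truncate $u$, $u'$ and $w'$ to finitely many slabs, and keep $w$ infinite. Given the configuration $\omega$ on $u$ and $u'$, the middle word has its FK law with the wiring induced by $\omega$. For $w$ this law dominates the free measure. By Step 3, if $\omega\ge\omega'$, the cluster partition of $u\cup u'$ obtained with $(\omega,w)$ is stochastically coarser than the one obtained with $(\omega',w')$.

For the marginal law of $\omega$, the conditional odds that an edge $e$ is open, given the other edges of $u$ and $u'$, are
\[
\frac{p_e}{1-p_e}\Big(\frac1q+\Big(1-\frac1q\Big)\pi_e\Big).
\]
Here $\pi_e$ is the probability that the endpoints of $e$ are connected, given those edges and given that $e$ is closed. So Holley's criterion \cite{Gr} applies, and the marginal with $w$ dominates the marginal with $w'$. The cluster partitions are therefore ordered. Removing the truncation gives $w\succeq w'$. \qed

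\section{The cost of a strong column}\label{sec:cost}

In this section we prove Proposition~\ref{th:cost}. We use only independence, (H-1) and continuity in total variation, so the proof covers the dual model too.

\subsection{Step 1: a criterion}
A \emph{cell} is a word that starts with a link and ends with a column. Let $\mathcal V$ be a Borel set of cells of a fixed length, and $\mathcal V_0$ a Borel set of link words of a fixed length, both of positive $\bbP_\beta$-probability. Suppose that there are $T$, $J_0$ and $\gep<1/C_0$ such that, for all $M\ge1$, all $v_1,\dots,v_M\in\mathcal V$ and all $v_0\in\mathcal V_0$,
\begin{equation}\label{eq:cells}
v_1\cdots v_Mv_0\succeq[b_1,\dots,b_M]_{J_0}\quad\text{for some $(T,\gep)$-bricks $b_1,\dots,b_M$.}
\end{equation}
Then
\begin{equation}\label{eq:crit}
\text{every }\ \theta>\frac{\log\bbP_\beta(\mathcal V)}{\log(C_0\gep)}\ \text{ is attainable at }\beta .
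\end{equation}
Indeed, take for $\mathcal F_\Gamma$ the words in \eqref{eq:cells} with $M=\lceil\Gamma/\log(1/(C_0\gep))\rceil$. Then use Proposition~\ref{th:bricks} and the continuity of $\bbP_{\beta'}(\mathcal V)$ and $\bbP_{\beta'}(\mathcal V_0)$ in $\beta'$.

As a first application, choose $J_0$ with $\bbP_\beta(H_0\ge J_0)>0$, and let $b$ consist of two columns with coupling $\Gamma\ge J_0$ joined by a link $J_0$. Its box is good if both columns and one horizontal edge are open. So $b$ is a $(T,1/(2C_0))$-brick if we take first $T$ and then $\Gamma$ large. Let $\mathcal V$ be the set of cells with one column, and $\mathcal V_0$ the set of link words with one column, whose links are at least $J_0$ and whose column is at least $2\Gamma$. By (H-1) both have positive probability. Hence some $\theta$ is attainable.

Let $\theta_*$ be the infimum of the attainable values, and suppose that $\theta_*>0$. Fix integers
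\begin{equation}\label{eq:mK}
m\ge5+(\theta_*+1)(K+5),\qquad K'\ge\max\big((m+1)(K+4),1/\theta_*\big).
\end{equation}
Then fix an attainable $\theta<\theta_*+1/(mK')$, with its link strength $J$ and its sets $\mathcal F_\Gamma$. Let $L\to\infty$ along the sequence in the statement, and set $\Gamma=K'\log L$. The constants $c>0$ below do not depend on $L$.

\subsection{Step 2: typical words can be used as spacers}
A \emph{spacer} is a column word $u$ with at most $L$ columns such that
\[
r(JuJ)\ge L^{-K}\qquad\text{and}\qquad\chi^*(JuJ)\le\log^2L .
\]

\begin{lemma}\label{th:spacer}
At least $cL$ integers $n\le L$ satisfy $\bbP_\beta(u_n\text{ is a spacer})\ge c$.
\end{lemma}

\begin{proof}
Let $w'=H_aV_{a+1}\cdots V_bH_b$ be a subword of $w_n$. A dual connection across $w'$ is at least as likely under $\phi^1_{w_n}$ as under $\phi^1_{w'}$. It extends to a dual connection across $w_n$ if one prescribed vertical edge is closed in each remaining column. Therefore
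\begin{equation}\label{eq:sub}
\chi^*(w')\le\exp\Big(\sum_{x\le a}V_x+\sum_{x>b}V_x\Big)\chi^*(w_n).
\end{equation}
By (H-1) there is $\ell$, independent of $L$, such that with probability at least $15/16$ we can find $a\le\ell$ and $b\ge n-\ell$ with $H_a\le J$ and $H_b\le J$. With probability tending to one, the first $\ell$ and the last $\ell$ vertical couplings sum to at most $\log\log L$.

Suppose that these two events and the event in \eqref{eq:hyp} all hold. Raising $H_a$ and $H_b$ to $J$ increases $r(w')$ and decreases $\chi^*(w')$. So by \eqref{eq:sub} the word $V_{a+1}\cdots V_b$ is a spacer. If $n$ satisfies \eqref{eq:hyp}, some deterministic pair $(a,b)$ thus gives a spacer with probability at least $1/(8(\ell+1)^2)$. Since $n-2\ell\le b-a\le n$, the lemma follows.
\end{proof}

\subsection{Step 3: strong columns separated by spacers form a brick}

\begin{lemma}\label{th:newbrick}
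Let $u^1,\dots,u^{m-1}$ be spacers and $w^j=Ju^jJ$. Let $b=\Gamma w^1\Gamma\cdots w^{m-1}\Gamma$, a column word with $m$ columns of coupling $\Gamma$. For large $L$, $b$ is a $(T,\gep)$-brick with $T=L^{K+3}$ and $\gep=e^{-m\Gamma}L^{K+4}$.
\end{lemma}

\begin{proof}
We work with the free measure of $\hat B_0$. Call \emph{lines} the $m$ columns with coupling $\Gamma$. Divide each of $S_0$ and $S_1$ into $L$ \emph{bands} of $L^{K+2}$ rows, and consider the following events.
\begin{enumerate}
\item[(a)] At most $m$ edges of the lines are closed in $\hat B_0$.
\item[(b)] In each band in which the lines are entirely open, every $w^j$ is crossed from wall to wall.
\item[(c)] $B_0$ is crossed from top to bottom.
\end{enumerate}
Under (a) and (b), in all but $m<L/2$ bands the vertices of the lines belong to a single cluster, which crosses $B_0$ from left to right. Under (c) these clusters meet a common vertical crossing. So the three events imply that $B_0$ is good.

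Event (a) fails with probability at most $(4mqTe^{-\Gamma})^{m+1}$. By \eqref{eq:rho}, (b) fails with probability at most $2mLe^{-L}$.

Suppose that (a) holds and (c) fails. Then a dual path crosses $B_0$ from left to right. So each line has exactly one closed edge in $\hat B_0$, at heights $t_1,\dots,t_m$ inside $B_0$. Moreover, for each $j<m$ the following event $D_j(t_j,t_{j+1})$ occurs: within the rows of $B_0$, a dual path crosses $w^j$ from height $t_j$ to height $t_{j+1}$.

Fix the heights and open the $m$ closed edges. The weight of a configuration is at most $(2qe^{-\Gamma})^m$ times the weight of its image. Given that the lines are entirely open, the words $w^j$ are independent, and $w^j$ has the FK law $\psi_j$ in which each wall is wired. By Lemma~\ref{th:mix}(2) and \eqref{eq:rho}, for every $t$
\[
\sum_{t'}\psi_j\big(D_j(t,t')\big)\le\chi^*(w^j)+4Te^{-L}\le1+\log^2L .
\]
We sum successively over $t_m,\dots,t_1$ and add the two previous bounds. The probability that $B_0$ is bad is at most
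\[
(4mqTe^{-\Gamma})^{m+1}+2mLe^{-L}+2T(2qe^{-\Gamma})^m(1+\log^2L)^{m-1}.
\]
By \eqref{eq:mK} this is at most $e^{-m\Gamma}L^{K+4}$ for large $L$.
\end{proof}

\subsection{Step 4: the gain in entropy}
Among the integers of Lemma~\ref{th:spacer} choose $N\ge cL/\log L$ that are more than $n_\Gamma$ apart. Read the random couplings from left to right, starting at a column. For a chosen $n$, let $\mathcal A_n$ be the event that the first $n$ columns form a spacer and are followed by a word of $\mathcal F_\Gamma$.

Put $\pi=\bbP_\beta(\mathcal F_\Gamma)\ge e^{-\theta\Gamma}$. We have $c\pi\le\bbP_\beta(\mathcal A_n)\le\pi$, and $\bbP_\beta(\mathcal A_n\cap\mathcal A_{n'})\le\pi^2$ for $n\ne n'$. Also $Ne^{-\theta\Gamma}\le1$, because $\theta K'\ge1$. The second moment method gives
\begin{equation}\label{eq:entropy}
\bbP_\beta\Big(\bigcup_n\mathcal A_n\Big)\ge c\min(1,N\pi)\ge\frac{cL}{\log L}\,e^{-\theta\Gamma}.
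\end{equation}

We now build a cell. We require first a word of $\mathcal F_{2\Gamma}$. Then we require $m-2$ times in succession the event in \eqref{eq:entropy}, each time restarting at the end of its first occurrence. These restarts are stopping times, so the trials are independent. Finally we require a spacer of one fixed length given by Lemma~\ref{th:spacer}. The result is a cell with at most $2mL$ columns. Let $\mathcal V$ be the set of such cells that have the most likely length. For large $L$,
\begin{equation}\label{eq:PV}
\bbP_\beta(\mathcal V)\ge\frac c{2mL}\Big(\frac{cL}{\log L}\Big)^{m-2}e^{-\theta m\Gamma}\ge L^{m-4}e^{-\theta m\Gamma}.
\end{equation}

Take $\mathcal V_0=\mathcal F_{2\Gamma}$. In $v_1\cdots v_Mv_0$, replace each word of $\mathcal F_\Gamma$ by $(J,\Gamma,J)$ and each word of $\mathcal F_{2\Gamma}$ by $(J,2\Gamma,J)$. Split each coupling $2\Gamma$ in two halves. We obtain $M$ bricks as in Lemma~\ref{th:newbrick}, glued along their extreme columns, with a spare coupling $\Gamma\ge J$ and a link $J$ at each end. So \eqref{eq:cells} holds with $J_0=J$ and $C_0\gep\le e^{-m\Gamma}L^{K+5}$.

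Fix one large $L$ in our sequence. By \eqref{eq:PV} and \eqref{eq:mK},
\[
\frac{\log\bbP_\beta(\mathcal V)}{\log(C_0\gep)}\le\frac{\theta mK'-(m-4)}{mK'-(K+5)}=\theta-\frac{m-4-\theta(K+5)}{mK'-(K+5)}\le\theta-\frac1{mK'}<\theta_* .
\]
By \eqref{eq:crit} some value smaller than $\theta_*$ is attainable, which is a contradiction. Hence $\theta_*=0$, and Proposition~\ref{th:cost} is proved. \qed

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Commun. Math. Phys. {\bf 130} (1990), 489--528.
\bibitem{CCB} E. Carlon, C. Chatelain and B. Berche, \emph{Critical behavior of the random Potts chain}, Phys. Rev. B {\bf 60} (1999), 12974.
\bibitem{CCFS} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett. {\bf 57} (1986), 2999.
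\bibitem{Co} O. Collin, \emph{Further results on the free energy of the random field Ising chain in the case of centered disorder}, arXiv:2511.18912.
\bibitem{CGGH} O. Collin, G. Giacomin, R. L. Greenblatt and Y. Hu, \emph{On the Lyapunov exponent for the random field Ising transfer matrix, in the critical case}, arXiv:2501.08797.
\bibitem{CGG} F. Comets, G. Giacomin and R. L. Greenblatt, \emph{Continuum limit of random matrix products in statistical mechanics of disordered systems}, Commun. Math. Phys. {\bf 369} (2019), 171--219.
\bibitem{DSS} J. De Moor, C. Sadel and H. Schulz-Baldes, \emph{Scaling of the Lyapunov exponent at a balanced hyperbolic critical point}, arXiv:2411.11063.
\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, \emph{Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021), 1363--1413.
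\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion, \emph{Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$}, Commun. Math. Phys. {\bf 349} (2017), 47--107.
\bibitem{Fi} D. S. Fisher, \emph{Critical behavior of random transverse-field Ising spin chains}, Phys. Rev. B {\bf 51} (1995), 6411.
\bibitem{GG} G. Giacomin and R. L. Greenblatt, \emph{Lyapunov exponent for products of random Ising transfer matrices: the balanced disorder case}, ALEA {\bf 19} (2022), 701--728.
\bibitem{GT} G. Giacomin and F. L. Toninelli, \emph{Smoothing effect of quenched disorder on polymer depinning transitions}, Commun. Math. Phys. {\bf 266} (2006), 1--16.
\bibitem{Gi} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Commun. Math. Phys. {\bf 16} (1970), 310--328.
\bibitem{GAL} R. L. Greenblatt, M. Aizenman and J. L. Lebowitz, \emph{Rounding of first order transitions in low-dimensional quantum systems with quenched disorder}, Phys. Rev. Lett. {\bf 103} (2009), 197201.
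\bibitem{Gr} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{KF} C. L. Kane and M. P. A. Fisher, \emph{Transport in a one-channel Luttinger liquid}, Phys. Rev. Lett. {\bf 68} (1992), 1220.
\bibitem{Le} J. L. Lebowitz, \emph{Coexistence of phases in Ising ferromagnets}, J. Stat. Phys. {\bf 16} (1977), 463--476.
\bibitem{LP} J. L. Lebowitz and C.-E. Pfister, \emph{Surface tension and phase coexistence}, Phys. Rev. Lett. {\bf 46} (1981), 1031.
\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, \emph{Domination by product measures}, Ann. Probab. {\bf 25} (1997), 71--95.
\bibitem{MW} B. M. McCoy and T. T. Wu, \emph{Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics}, Phys. Rev. {\bf 176} (1968), 631--643.
\bibitem{SeM} T. Senthil and S. N. Majumdar, \emph{Critical properties of random quantum Potts and clock models}, Phys. Rev. Lett. {\bf 76} (1996), 3001.
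\bibitem{ShM} R. Shankar and G. Murthy, \emph{Nearest-neighbor frustrated random-bond model in $d=2$: some exact results}, Phys. Rev. B {\bf 36} (1987), 536.
\bibitem{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. {\bf 141} (2013), 475--480.
\end{thebibliography}

\end{document}
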